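\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\mathbf g}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathsf N}
\newcommand{\D}{\mathsf D}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\SOS}{\mathsf{SOS}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dem}{dem}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sum-of-squares gaps for Sparsest Cut]{The integrality gap of the degree 4 sum-of-squares relaxation for Sparsest Cut is at least $(\log n)^{\frac14-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the degree $4$ sum-of-squares relaxation for Sparsest Cut has integrality gap at least $(\log n)^{\frac14-o(1)}$ on $n$-vertex inputs with uniform demands. For the relaxation of any fixed degree, the gap is at least $(\log n)^{\frac18-o(1)}$. Thus a polylogarithmic gap, which Naor and Young established with the optimal exponent for the Goemans--Linial program, persists throughout the constant levels of the Lasserre hierarchy. The input consists of two polyhedral partitions of Gaussian space. A set that is nearly a union of cells of both partitions must have large perimeter, and we show that low degree sums of squares can certify only a small part of this isoperimetric inequality.
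\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a set of size $n$, and let $C,D$ be symmetric nonnegative matrices indexed by $V$, called capacities and demands. For $x\in\{-1,1\}^V$ write
$$
\cp(x)=\frac14\sum_{\{u,w\}}C_{uw}(x_u-x_w)^2,\qquad \dem(x)=\frac14\sum_{\{u,w\}}D_{uw}(x_u-x_w)^2 .
$$
We identify a cut $x$ with the set $\{x=-1\}$. The \emph{Sparsest Cut Problem} asks for $\OPT(C,D)$, the minimum of $\cp(x)/\dem(x)$. The demands are \emph{uniform} if all the entries of $D$ are equal.

The best known approximation algorithm is the Goemans--Linial semidefinite program. Naor and Young \cite{NY} proved that its integrality gap is $\Omega(\sqrt{\log n})$, and Chang, Naor and Ren \cite{CNR} proved the matching upper bound. For uniform demands, the upper bound $O(\sqrt{\log n})$ is due to Arora, Rao and Vazirani \cite{ARV}, and a lower bound of order $\sqrt{\log n}/(\log\log n)^3$ was recently obtained in \cite{OAI}.

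These lower bounds concern one particular relaxation. The natural candidates for improving on it are the sum-of-squares relaxations \cite{Las,Par}, which are at least as strong from degree $4$ onwards. Let $\rho_{2q}(n)$ be the integrality gap of the degree $2q$ relaxation on $n$-vertex inputs with uniform demands and real capacities. We know of no published lower bound on $\rho_4(n)$ that is a power of $\log n$, even if general demands are allowed.

\begin{thm}\label{thm:main}
As $n\to\infty$ we have $\rho_4(n)\ge(\log n)^{\frac14-o(1)}$. Moreover, $\rho_{2q}(n)\ge(\log n)^{\frac18-o(1)}$ for every fixed integer $q\ge2$.
\end{thm}

The upper bound of \cite{ARV} applies to all of these relaxations. Theorem~\ref{thm:main} does not reach its exponent $\frac12$; see Section~\ref{sec:history}.

\subsection{The sum-of-squares relaxation}
A \emph{pseudo-expectation} of degree $2q$ is a linear functional $\widetilde\E$ on the polynomials of degree at most $2q$ on $\{-1,1\}^V$ such that $\widetilde\E 1=1$ and $\widetilde\E f^2\ge0$ whenever $\deg f\le q$. Let $\SOS_{2q}(C,D)$ be the infimum of $\widetilde\E\cp/\widetilde\E\dem$ over pseudo-expectations with $\widetilde\E\dem>0$. Then $\rho_{2q}(n)$ is the supremum of $\OPT/\SOS_{2q}$ over connected inputs with uniform demands. The inequality $\widetilde\E[(x_u-x_w)^2(x_z-x_w)^2]\ge0$ is the triangle inequality of Goemans and Linial.

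The cone of sums of squares of polynomials of degree at most $q$ is closed. So, by duality, for every $\lambda\le\SOS_{2q}(C,D)$ there is a polynomial $F$ of degree at most $q$, with values in a Euclidean space, such that
\begin{equation}\label{eq:certificate}
\forall\,x\in\{-1,1\}^V,\qquad \cp(x)-\lambda\dem(x)=\|F(x)\|^2 .
\end{equation}

\subsection{A poorly-certifiable input}\label{sec:instance}
Fix $q\ge2$ and $\delta\in(0,\frac1{100})$, and let $m$ be a sufficiently large integer.\footnote{The notations $a\lesssim b$ and $a=O(b)$ mean that $a\le\mathsf Kb$, where $\mathsf K$ depends only on $q$ and $\delta$. We write $a\asymp b$ if $a\lesssim b\lesssim a$. The Euclidean norm on $\R^m$ is $|\cdot|$, and $\sgn0=1$.} Set
$$
B=m^\delta,\qquad \Delta=m^{-20},\qquad \ell=\lceil40/\delta\rceil,\qquad N=m^{6\ell}.
$$

\begin{lem}\label{lem:dict}
There are a set $\mathcal D_1=\{e_1,\dots,e_m,g_1,\dots,g_N\}$ of pairwise non-parallel unit vectors in $\R^m$, where $e_1,\dots,e_m$ is the standard basis, and an orthogonal matrix $U$ with the following properties. Put $\mathcal D_2=U\mathcal D_1$, let $\g_1$ be uniform on $\{\pm g_1,\dots,\pm g_N\}$, and put $\g_2=U\g_1$. Then
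\begin{equation}\label{eq:design}
\forall\, j\le\ell,\qquad \big\|\E\g_1^{\otimes j}-\E\g_2^{\otimes j}\big\|_{\rm HS}\lesssim m^{-3\ell},
\end{equation}
and all vectors $v=\sum_{g\in\mathcal D_1}a_gg$ and $v'=\sum_{g\in\mathcal D_2}a'_gg$ satisfy
\begin{equation}\label{eq:kashin}
|v|\lesssim|v-v'|+m^{-\frac12+\delta}(\|a\|_1+\|a'\|_1).
\end{equation}
\end{lem}

Let $\gamma$ be the standard Gaussian measure on $\R^m$, and let $\Omega$ be the set of those $x\in\R^m$ with $|\langle g,x\rangle|<B$ for all $g\in\mathcal D_1\cup\mathcal D_2$. Both $1-\gamma(\Omega)$ and the Gaussian perimeter of $\Omega$ are at most $m^{-10}$.

For $s\in\{1,2\}$, the hyperplanes $\langle g,x\rangle\in\Delta\Z$ with $g\in\mathcal D_s$ cut $\Omega$ into open convex cells. Let $V_s$ be the set of these cells, and let $V$ be the disjoint union of $V_1$ and $V_2$. Only $m^{O(1)}$ hyperplanes meet $\Omega$, so $\log|V|\lesssim m\log m$. Define capacities $C$ as follows.
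\begin{itemize}
\item If $u,w\in V_s$ share a facet, then $C_{uw}$ is the Gaussian surface measure of that facet.
\item If $u\in V_1$ and $w\in V_2$, then $C_{uw}=\sqrt m\,\gamma(u\cap w)$.
\end{itemize}
All other capacities vanish. Let $\mu$ be the probability measure on $V_1$ given by $\mu(u)=\gamma(u)/\gamma(\Omega)$.

\begin{thm}\label{thm:iso}
Every $A\subseteq V$ with $\frac1{10}\le\mu(A)\le\frac9{10}$ satisfies $\cp(A)\ge m^{\frac12-2\delta}$.
\end{thm}

\begin{thm}\label{thm:sos}
Let $\pi\le2\mu$ be a probability measure. Suppose that $C^+\ge C$ entrywise, and that the entries of $C^+-C$ sum to at most $m^{-3}$. Then
$$
\SOS_4(C^+,\pi\otimes\pi)\le m^{\frac14+4\delta}\qquad\text{and}\qquad \SOS_{2q}(C^+,\pi\otimes\pi)\le m^{\frac38+4\delta}.
$$
\end{thm}

\subsection{From isoperimetry to integrality gaps}
We now deduce Theorem~\ref{thm:main}. Given $n$, let $m$ be the largest integer with $m^{1+\delta}\le\log n$. Then $\zeta=|V|/n\le m^{-5}$. Write $\Lambda=m^{\frac12-2\delta}$.

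Among the sets $A\subseteq V$ with $\mu(A)\le\frac9{10}$ and $\cp(A)\le\Lambda\mu(A)$, choose a set $A_0$ of maximal measure. By Theorem~\ref{thm:iso} we have $\mu(A_0)<\frac1{10}$. Let $\pi$ be $\mu$ conditioned on the complement of $A_0$. If $0<\pi(A)\le\frac12$, then maximality gives
$$
\cp(A)+\cp(A_0)\ge\cp(A\cup A_0)>\Lambda\mu(A\cup A_0),
$$
so $\cp(A)\ge\Lambda\mu(A\setminus A_0)$. Hence $\OPT(C,\pi\otimes\pi)\ge\Lambda/2$.

Choose positive integers $n_u\ge(n-|V|)\pi(u)$ whose sum is $n$, and put
$$
\pi^+(u)=\frac{n_u}n,\qquad C^+=C+\Lambda\big(\pi^+\otimes\pi^+-(1-\zeta)^2\pi\otimes\pi\big).
$$
Then $C^+$ satisfies the assumption of Theorem~\ref{thm:sos}. Also, $\OPT(C^+,\pi^+\otimes\pi^+)\ge\Lambda/2$ and $\SOS_{2q}(C^+,\pi^+\otimes\pi^+)\le2\SOS_{2q}(C^+,\pi\otimes\pi)$.

Finally, replace each $u\in V$ by $n_u$ copies. Place the capacity $C^+_{uw}$ between the first copies of $u$ and $w$, place capacity $\Lambda$ between any two copies of the same vertex, and give every pair demand $n^{-2}$. The optimum is still at least $\Lambda/2$. The value of the relaxation does not increase, since one may assign the same variable to all copies of a vertex. Therefore $\rho_4(n)\gtrsim m^{\frac14-6\delta}$ and $\rho_{2q}(n)\gtrsim m^{\frac18-6\delta}$. Since $\delta$ is arbitrary, Theorem~\ref{thm:main} follows. \qed

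\subsection{Overview of the proof of Theorem~\ref{thm:sos}}
We bound $\lambda$ in \eqref{eq:certificate} by evaluating that identity on random cuts. A half-space whose unit normal is a combination of $k$ elements of $\mathcal D_s$ can be approximated in $V_s$ at cost $\sqrt k$. We call such a random normal \emph{of type $s$}. No normal is cheap in both partitions. However, the two types cannot be told apart by low degree polynomials if the half-space is blurred at a scale slightly larger than $k^{-1/2}$.

Let $H^*,H'^*$ be the cheap cuts of $V_1,V_2$, and let $X,X'$ be blurred versions whose law does not reveal the type. We consider the quantity
\begin{equation}\label{eq:T}
T=\I_1\|F(H^*,X')\|^2+\I_2\|F(X,H'^*)\|^2-\I_1\|F(X,X')\|^2,
\end{equation}
where $\I_s$ integrates over half-spaces of type $s$. The cost of $X$ and $X'$ cancels in \eqref{eq:T}, which gives an upper bound on $T$ that decreases linearly in $\lambda$. On the other hand, $T$ can be negative only through those components of $F$ that are sensitive to fine details in both partitions simultaneously. Independent small translations of the two cuts make these components small.

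In degree $4$ the blurred objects can be real-valued, and the negative term is absorbed by a positive one. In higher degree they have to be genuine cuts. We obtain such cuts by adding many random sawtooth waves, each of which can absorb a small change of the normal. The perimeter of these waves is the reason for the smaller exponent.

\subsection{Historical overview and directions for further research}\label{sec:history}
The first unbounded gap for the Goemans--Linial program is due to Khot and Vishnoi \cite{KV}, and for uniform demands to Devanur, Khot, Saket and Vishnoi \cite{DKSV}. Gaps that survive additional Sherali--Adams constraints were found in \cite{KS,RS,KM}; the bound of \cite{KM} is $\exp(\Omega(\sqrt{\log\log n}))$. Sums of squares are more powerful. They solve the Unique Games instances that underlie this line of work \cite{BBHKSZ}, as well as the instances of \cite{DKSV}; see \cite{OZ}. Guruswami, Sinop and Zhou \cite{GSZ} proved a gap of some constant larger than $1$ in linear degree. By \cite{OAIhard}, approximating the uniform problem within any constant factor is NP-hard.

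The closest predecessor of our input is \cite{OAI}. We take from it the idea of tying together several hyperplane arrangements in one parameter space, and of bounding the optimum by comparing smoothed gradients. That work treats only the Goemans--Linial program. Inequality \eqref{eq:kashin} is in the spirit of Kashin's decomposition \cite{Kas}. We also use Maurey's empirical method \cite{Pis81}, the Maurey--Pisier rotation argument \cite{Pis86}, Lindeberg's replacement method, and the logarithmic bound for triangular truncation \cite{KP}. The use of many waves, of which any few points interact with only a part, is modelled on secret sharing.

The main question that remains is whether $\rho_{2q}(n)=(\log n)^{\frac12-o(1)}$. We can neither prove nor refute this, even for $q=2$. Our method pays $\sqrt k$ for the cuts and $\sqrt{m/k}$ for the blurring, so it cannot pass the exponent $\frac14$.

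\section{The isoperimetric inequality}

\begin{proof}[Proof of Lemma~\ref{lem:dict}]
Choose $g_1,\dots,g_N$ independently and uniformly from the unit sphere. For each even $j$, the expected squared Hilbert--Schmidt distance between $\frac1N\sum_ig_i^{\otimes j}$ and its mean is at most $1/N$, and this mean is invariant under rotations. The odd moments of $\g_s$ vanish. So there is a choice for which \eqref{eq:design} holds for every $U$.

Let $k_0=\lfloor m^{1-\delta}\rfloor$ and let $U$ be Haar-distributed. Take $\frac14$-nets in the unit spheres of all subspaces spanned by $k_0$ elements of $\mathcal D_1$. A union bound shows that, with probability at least $1-2(9(N+m))^{2k_0}e^{-m/32}>0$, we have $|\langle x,x'\rangle|\le\frac12|x||x'|$ whenever $x$ and $x'$ are combinations of at most $k_0$ elements of $\mathcal D_1$ and $\mathcal D_2$, respectively. Such vectors satisfy $|x|\le2|x-x'|$. By sampling $k_0$ terms with probabilities proportional to the absolute values of the coefficients, we find such $x,x'$ with $|v-x|\le\|a\|_1/\sqrt{k_0}$ and $|v'-x'|\le\|a'\|_1/\sqrt{k_0}$. This gives \eqref{eq:kashin}.
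\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
All norms of functions in this proof are taken in $L_1(\gamma)$. Let $(\mathsf P_t)_{t\ge0}$ be the Ornstein--Uhlenbeck semigroup. The rotation argument of \cite{Pis86} gives
\begin{equation}\label{eq:pisier}
\forall\, t\in(0,\infty],\qquad \|f-\mathsf P_tf\|\lesssim\min\{1,\sqrt t\}\,\|\nabla f\| .
\end{equation}
By approximation, this also holds for indicators of polyhedral sets, with the Gaussian perimeter in place of $\|\nabla f\|$.

Let $h_s$ be the indicator of the union of the cells in $A\cap V_s$. Inside $\Omega$, its distributional gradient is carried by facets whose normals lie in $\mathcal D_s$. Since $\nabla \mathsf P_t=e^{-t}\mathsf P_t\nabla$, we can write
$$
\nabla \mathsf P_th_s=\sum_{g\in\mathcal D_s}a_{s,g}\,g+b_s,\qquad\text{where}\qquad \sum_g\|a_{s,g}\|\le\cp(A)\quad\text{and}\quad\|b_s\|\le m^{-10}.
$$
The function $h=h_1-h_2$ satisfies $|h|\le1$ and $\|h\|\le\cp(A)/\sqrt m$. For a unit vector $\theta$ and a standard Gaussian vector $Z$,
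$$
\langle\nabla \mathsf P_th(x),\theta\rangle=(e^{2t}-1)^{-\frac12}\,\E\Big[\langle Z,\theta\rangle\, h\big(e^{-t}x+\sqrt{1-e^{-2t}}Z\big)\Big].
$$
Splitting according to whether $|\langle Z,\theta\rangle|\le B$, we get $\sqrt t\,|\nabla \mathsf P_th|\le B\,\mathsf P_t|h|+m^{-10}$. A pointwise application of \eqref{eq:kashin} now yields
$$
\forall\,t\in(0,1],\qquad \sqrt t\,\|\nabla \mathsf P_th_1\|\lesssim m^{-\frac12+\delta}\cp(A)+m^{-10}.
$$
Let $t_0\asymp1/m$ be a power of $2$. Apply \eqref{eq:pisier} to $h_1-\mathsf P_{t_0}h_1$, to $\mathsf P_th_1-\mathsf P_{2t}h_1$ for dyadic $t\in[t_0,1)$, and to $\mathsf P_1h_1-\mathsf P_\infty h_1$. Summing gives
$$
1\lesssim\|h_1-\mathsf P_\infty h_1\|\lesssim(\log m)\,m^{-\frac12+\delta}(\cp(A)+1),
$$
which implies the theorem.
\end{proof}

\section{Half-spaces with sparse normals}\label{sec:sparse}

From now on the capacities are $C^+$, the demands are $\pi\otimes\pi$, and \eqref{eq:certificate} holds with $0\le\lambda\le m$. It suffices to bound $\lambda$, since we may take $\lambda=\min\{m,\SOS_{2q}\}$.

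For $z\in\R^V$ put $\cp(z)=\frac12\sum_{\{u,w\}}C^+_{uw}|z_u-z_w|$; on cuts this agrees with the earlier definition. Write $\cp=\cp_1+\cp_2+\cp_0$, corresponding to pairs inside $V_1$, pairs inside $V_2$, and mixed pairs. For cuts $x$ of $V_1$ and $x'$ of $V_2$ we have
\begin{equation}\label{eq:split}
\|F(x,x')\|^2=p_1(x)+p_2(x')+p_0(x,x'),
\end{equation}
where $p_1=\cp_1-\lambda\dem$, $p_2=\cp_2$, and $p_0$ is the polynomial, affine in each argument, that equals $\cp_0$ on cuts.

For $u\in V_s$ and $g\in\mathcal D_s$, let $z_g(u)=\Delta\lfloor\langle g,x\rangle/\Delta\rfloor$, where $x\in u$. Let $y(u)=\sum_gz_g(u)g$, where the sum is only over the orthonormal basis contained in $\mathcal D_s$. We call $y(u)$ the \emph{grid point} of $u$. It is within $\sqrt m\Delta$ of every point of $u$. Hence
\begin{equation}\label{eq:bounded}
|y(u)|\le m\qquad\text{and}\qquad |\langle g,y(u)\rangle|\le2B\quad\text{for all } g\in\mathcal D_1\cup\mathcal D_2 .
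\end{equation}
The facets in $V_s$ with a given normal $g$ have total Gaussian measure at most $2/\Delta$, and only $z_g$ changes across them. Call $z\in\R^V$ \emph{coarse} if on each $V_s$ it is a function of at most $2m$ of the coordinates $z_g$. Then every coarse cut has capacity at most $m^{22}$.

Fix an integer $\sqrt m\le k\le2m^{3/4}$ and put
$$
\e=m^{3\delta}/\sqrt k .
$$
A \emph{normal of type $s$} is $v=k^{-1/2}(\g_s^{(1)}+\dots+\g_s^{(k)})$, where the summands are independent copies of $\g_s$. It satisfies $\E|v|^2=1$ and $\E|v|^4\le3$, so $\E|v|\asymp1$. For a random quantity $\Xi$ that depends on $v$ and on a threshold $t\in\R$, write
$$
\I_s\Xi=\int_{-m}^m\E\,\Xi\,\mathrm dt,\qquad\text{where $v$ has type $s$}.
$$
Define $G(u)=\langle v,y(u)\rangle$ for $u\in V$. If $v$ has type $s$, then it comes with a representation $v=\sum_{g\in\mathcal D_s}a_gg$ that has at most $k$ nonzero terms and $\|a\|_1\le\sqrt k$. In this case define $G^*(u)=\sum_ga_gz_g(u)$ for $u\in V_s$. Both $G(u)$ and $G^*(u)$ are at most $m/2$ in absolute value, and they are within $m^{-19}$ of $\langle v,x\rangle$ for every $x\in u$.

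We will use the following estimates. In (a) and (b), the excess $C^+-C$ contributes only $O(m^{-2})$.

\smallskip\noindent
(a) Let $\Theta:\R\to[-3,3]$ have total variation $O(1)$. Then $\I_s\cp_s(\Theta(G^*-t))\lesssim\sqrt k$, and $\I_s\cp_{s'}(\Theta(G-t))\lesssim\sqrt m$ for all $s,s'\in\{1,2\}$. Indeed, $\sum_ga_gz_g$ changes by $|a_g|\Delta$ across a facet with normal $g$, and the coefficients of $G$ have $\ell_1$ norm at most $\sqrt m|v|$.

\smallskip\noindent
(b) Let $\eta\ge1/m$. Suppose that $z\in[-3,3]^V$ depends on $t$, and that $z_u=z_w$ whenever $x\in u\cap w$ and $|\langle v,x\rangle-t|>\eta$. Then $\int_{-m}^m\cp_0(z)\,\mathrm dt\lesssim\sqrt m\,\eta$.

\smallskip\noindent
(c) If $|c|\le1$, then $\I_1\dem(\sgn(G^*-t-c))\gtrsim1$. Indeed, this integral equals $\frac12\E|G^*(u)-G^*(w)|$ for independent $u,w\sim\pi$. Gaussian points $x\in u$ and $x'\in w$ have joint density at most $5$ relative to $\gamma\otimes\gamma$. Thus $|\langle v,x-x'\rangle|\ge|v|/10$ with probability at least $\frac12$.

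\smallskip
Call $\Xi$ \emph{neutral} if $|\I_1\Xi-\I_2\Xi|\lesssim m^{-16}$. The next lemma is our source of neutral quantities.

\begin{lem}\label{lem:taylor}
Let $P$ be a polynomial of degree at most $2q$, in any number of variables, with $|P|\le1$ on the unit cube. Attach a grid point $y_j$ to the $j$th variable. Let $Z$ be a Gaussian vector with law $N(0,\sigma^2I_m)$, where $0\le\sigma\le2m^{-3\delta}$. Let $f_j:\R\to[-3,3]$ be random functions, possibly depending on $Z$, with $|f_j^{(i)}|\lesssim m^{-2\delta i}$ for $i\le\ell$. Then
$$
\Psi(g)=\E\Big[e^{\langle Z,g\rangle-\sigma^2|g|^2/2}\,P\big((f_j(\langle g,y_j\rangle))_j\big)\Big]
$$
satisfies $|\E\Psi(\g_1)-\E\Psi(\g_2)|\lesssim m^{-40}$.
\end{lem}

\begin{proof}
By polynomial interpolation and polarization, the derivatives of $P$ at points with coordinates in $[-3,3]$ are multilinear forms of norm $O(1)$ on $\ell_\infty$. So if $|g|=1$, $b\ge1$ and $|\langle g,y_j\rangle|\le b$ for all $j$, then
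$$
\Big|\frac{\mathrm d^i}{\mathrm dr^i}\Psi(rg)\Big|\lesssim(bm^{-2\delta})^i\qquad\text{for } r\in[0,1]\text{ and } i\le\ell.
$$
By \eqref{eq:bounded} we may take $b=2B$ for $g=\g_s$. Hence $\Psi(\g_s)$ is within $O(m^{-\delta\ell})=O(m^{-40})$ of the Taylor polynomial of degree $\ell-1$ at the origin. For an arbitrary unit vector $g$ we may take $b=m$, which gives $\|\nabla^i\Psi(0)\|_{\rm HS}\lesssim m^{3i/2}$. Now apply \eqref{eq:design} to the Taylor polynomial.
\end{proof}

By replacing the $k$ summands of $v$ one at a time, we obtain the following criterion.

\smallskip\noindent
(N) \emph{A function $\Xi(v,t)$ is neutral if, for every $v\in\R^m$ and every $t$, the function $g\mapsto\Xi(v+g/\sqrt k,t)$ agrees on $\pm\mathcal D_1\cup\pm\mathcal D_2$ with a linear combination of functions $\Psi$ as in Lemma~\ref{lem:taylor} whose coefficients have absolute sum $O(m^{22})$.}

\smallskip
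In particular, take a polynomial of degree at most $2q$ that is $O(m^{22})$ on the unit cube. Substitute for its variables functions of the numbers $G(u)$ that are bounded by $3$ and whose $i$th derivatives are $O(\e^{-i})$. The result is neutral, by the case $\sigma=0$.

\begin{lem}\label{lem:three}
Let $\xi_s,\xi_s^*$ be vectors in a Hilbert space $\mathcal H_s$, for $s=1,2$. Put $a_s=\|\xi_s\|$ and $d_s=\|\xi_s^*-\xi_s\|$. Then
$$
\|\xi_1^*\|^2+\|\xi_2^*\|^2-\|\xi_1\|^2\ge-2d_1\big(d_2+|a_1-a_2|\big).
$$
\end{lem}

\begin{proof}
Write $a=a_1$, $d=d_1$ and $e=d_2+|a_1-a_2|$. The left hand side is at least $(a-d)_+^2+(a-e)_+^2-a^2$. If $d,e\le a$, then this equals $(a-d-e)^2-2de$. If $d>a$, then it is at least $-2ae\ge-2de$. The case $e>a$ is symmetric.
\end{proof}

\section{Degree four}

In this section $q=2$, $k=\lceil\sqrt m\rceil$ and $\eta=100\e$. We shall prove that
\begin{equation}\label{eq:goal4}
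\lambda\lesssim M,\qquad\text{where}\qquad M=\sqrt k+\sqrt m\,\eta\asymp m^{\frac14+3\delta}.
\end{equation}

\subsection{Extending the certificate to real vectors}
The left hand side of \eqref{eq:certificate} is even. So we may replace $F$ by the pair $(F^{\rm even},x_{u_0}F^{\rm odd})$, where $u_0$ is any vertex, and assume that $F$ is even. As $F(\1)=0$, it follows that $F(x)=\sum_{\{u,w\}}c_{uw}(x_u-x_w)^2$ for some vectors $c_{uw}$. This formula extends $F$ to $\R^V$. Write $F(z)=\B(z,z)$ with $\B$ symmetric and bilinear, and note that $\B(\1,\cdot)=0$. Vectors in $\R^{V_s}$ are extended by zero when they are inserted into $\B$.

We have $\|F(\1_A)\|^2\le\cp(A)$ for every $A\subseteq V$. Also, $2\B(\1_A,\1_{A'})=F(\1_{A\cup A'})-F(\1_A)-F(\1_{A'})$ for disjoint sets $A,A'$. Splitting arbitrary sets along their intersection gives $\|\B(\1_A,\1_{A'})\|^2\lesssim\cp(A)+\cp(A')$. Integrating over level sets, we get
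\begin{equation}\label{eq:polar}
\forall\,z,z'\in[-3,3]^V,\qquad \|\B(z,z')\|^2\lesssim\cp(z)+\cp(z').
\end{equation}
In particular, $\|\B(z,z')\|\lesssim m^{11}\|z\|_\infty\|z'\|_\infty$ if $z$ and $z'$ are coarse.

For independent random vectors $x\in\R^{V_1}$ and $x'\in\R^{V_2}$, write $\N(x,x')=\E\|F(x,x')\|^2$. Say that $x$ and $\tilde x$ \emph{match} if $\E x_u=\E\tilde x_u$ and $\E x_u^2=\E\tilde x_u^2=1$ for all $u$. If $x,\tilde x$ match and $x',\tilde x'$ match, then
\begin{equation}\label{eq:mixed}
\N(x,x')-\N(\tilde x,x')-\N(x,\tilde x')+\N(\tilde x,\tilde x')=0 .
\end{equation}
To see this, expand the homogeneous quartic $\|F\|^2$ into monomials. A monomial contributes nothing to \eqref{eq:mixed} if its part in $V_1$ or its part in $V_2$ is constant, linear, or the square of a variable. The remaining monomials have the form $x_ux_wx'_{u'}x'_{w'}$ with four distinct variables. Their coefficients vanish, because $\|F\|^2$ agrees with a quadratic polynomial on the discrete cube.

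\subsection{Blurred half-spaces}
Fix a smooth, odd, nondecreasing function $\psi_0$ that equals $\sgn$ outside $[-1,1]$. Put
$$
\psi(a)=\psi_0(a/\e),\qquad \phi(a)=\frac{\psi(a+\eta)-\psi(a-\eta)}2,\qquad \kappa=\frac{\int(1-\psi^2)}{\int\phi^2}\le\frac1{99}.
$$
Take the following independent random variables: uniform signs $\sigma_1,\sigma_2,\sigma_3$, and variables $\xi,\tau,\xi_1$ with densities proportional to $\psi'$, $\phi^2$ and $1-\psi^2$, respectively. Put $\tau_1=\eta\sigma_3+\xi_1$, so that $|\tau|,|\tau_1|\le2\eta$. Define random vectors in $\R^{V_1}$ by
\begin{gather*}
H=\sgn(G-t-\tau-\eta\sigma_1-\xi),\qquad L=\psi(G-t-\tau-\eta\sigma_1),\\
Y=\sqrt\kappa\,\sigma_2\,\phi(G-t-\tau_1),\qquad X=L+Y .
\end{gather*}
Averaging $H$ over $\xi$ gives $L$. The choice of $\tau$ and $\tau_1$ ensures that $\E(1-L_u^2)=\E Y_u^2$, since both sides are the same multiple of the same convolution. Thus $X$ and $H$ match. Let $f=\E X$, and let $I$ be the cut obtained by rounding $f$ to $\pm1$ independently at each grid point. Then $I$ matches $X$ as well. If $v$ has type $1$, a star indicates that $G$ is replaced by $G^*$. Thus $X^*$ and $H^*$ match, with mean $f^*$.

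Primed vectors are defined in the same way on $V_2$, using independent copies of the auxiliary variables and the threshold $t+h$ in place of $t$. There, stars refer to type $2$. The shift $h$ has density $e^{-|h|/\eta}/(2\eta)$. In this section $\E$ and $\N$ are conditional on $(v,t,h)$, and $\I_s$ includes the average over $h$.

We write $\Xi\approx\Xi'$ if $\I_s|\Xi-\Xi'|\lesssim m^{-5}$ for the type $s$ under discussion. By (a) and \eqref{eq:polar}, $\B$ evaluated on any two of the above vectors has norm $O(m)$ in $L_2(\I_s)$. All of these vectors are coarse, and $X,L,f$ differ from their starred versions by $O(m^{-18})$ uniformly. So adding or removing the star on $X$, $L$ or $f$ changes a value of $\B$ by $O(m^{-6})$ in $L_2(\I_s)$, and changes the squared norms below only up to $\approx$. The same holds for primed vectors. Finally, all the quadratic expressions in $\B$ below that involve only $X,L,Y,f,I$ and their primed versions are neutral, by (N).

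Let $T=\I_1\N(H^*,X')+\I_2\N(X,H'^*)-\I_1\N(X,X')$, as in \eqref{eq:T}.

\subsection{The upper bound on $T$}
Put $\Theta_1=\N(X,I')-\E p_2(I')$ and $\Theta_2=\N(I,X')-\E p_1(I)$. By \eqref{eq:mixed} and \eqref{eq:split},
$$
\N(X,X')=\Theta_1+\Theta_2-p_0(f,f')\qquad\text{and}\qquad \N(X,H')=\Theta_1+\E p_2(H').
$$
If $v$ has type $1$, then \eqref{eq:mixed} also gives
\begin{align*}
\N(H^*,X')&=\N(X^*,X')+\N(H^*,H')-\N(X^*,H')\\
&\approx\N(X,X')+\E p_1(H^*)+p_0(f^*,f')-\Theta_1 .
\end{align*}
Symmetrically, if $v$ has type $2$, then
\begin{align*}
\N(X,H'^*)&\approx\N(X,X')+\E p_2(H'^*)+p_0(f,f'^*)-\Theta_2\\
&\le\E p_2(H'^*)+p_0(f,f'^*)+\Theta_1 .
\end{align*}
The quantity $\Theta_1$ is neutral, so it cancels in $T$. Using (a), (b) and (c), we conclude that for some $c\gtrsim1$,
\begin{equation}\label{eq:upper4}
T\le O(M)-c\lambda .
\end{equation}

\subsection{The lower bound on $T$}
The vector $F(x,x')=\B(x,x)+\B(x',x')+2\B(x,x')$ is the sum of four orthogonal components:
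\begin{gather*}
\E F,\qquad \B(x,x)-\E\B(x,x)+2\B(x-\E x,\E x'),\\
\B(x',x')-\E\B(x',x')+2\B(\E x,x'-\E x'),\qquad 2\B(x-\E x,x'-\E x').
\end{gather*}
Accordingly, $T$ is a sum of four contributions. For the first three we use Lemma~\ref{lem:three} with $\mathcal H_s=L_2(\I_s)$. We take $\xi_s$ to be the relevant component of $F(X,X')$, and $\xi_1^*,\xi_2^*$ to be that of $F(H^*,X')$ and $F(X,H'^*)$, respectively. Neutrality gives $|a_1-a_2|\lesssim m^{-8}$.

The second component depends on $x'$ only through its mean. Hence $d_2\lesssim m^{-6}$ and $d_1\lesssim m$, and its contribution is at least $-1$. The same is true of the third component, with the roles of $d_1$ and $d_2$ exchanged.

For the first component, $d_1$ is within $O(m^{-6})$ of the $L_2(\I_1)$ norm of
$$
\E\B(H^*,H^*)-\E\B(X^*,X^*)=\E\B(H^*-L^*,H^*-L^*)-\E\B(Y^*,Y^*).
$$
The vectors $H^*-L^*$ and $Y^*$ vanish where $|G^*-t|>4\eta$. So (a), (b) and \eqref{eq:polar} give $d_1^2\lesssim M$. Likewise $d_2^2\lesssim M$, and the contribution is at least $-O(M)$.

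For the fourth component, write $Q(x,x')=4\E\|\B(x-\E x,x'-\E x')\|^2$. This is a bilinear function of the two covariance matrices, and it is nonnegative when both are positive semidefinite. We have $\operatorname{Cov}H^*\succeq\operatorname{Cov}L^*$ and $\operatorname{Cov}X=\operatorname{Cov}L+\operatorname{Cov}Y$. After removing stars and using neutrality, the contribution is therefore at least
$$
\I_1\big[Q(L,X')+Q(X,L')-Q(X,X')\big]-1=\I_1\big[Q(L,L')-Q(Y,Y')\big]-1 .
$$
We claim that the last integral is nonnegative. For $v$ of type $1$, define
$$
\omega(b)=4\int_\R\E_v\big\|\B\big(\phi(G-t)|_{V_1},\phi(G-t-b)|_{V_2}\big)\big\|^2\,\mathrm dt .
$$
The part of $L$ that is odd in $\sigma_1$ is $-\sigma_1\phi(G-t-\tau)$. Since $|G|\le m/2$, we may translate the variable $t$ to obtain
$$
\I_1Q(L,L')\ge\E\,\omega(h+\tau'-\tau)\qquad\text{and}\qquad \I_1Q(Y,Y')=\kappa^2\,\E\,\omega(h+\tau_1'-\tau_1),
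$$
where the expectations include $h$. The densities of both arguments of $\omega$ are within a factor $e^4$ of the density of $h$. As $e^8\kappa^2<1$, the claim follows.

Altogether $T\ge-O(M)$. Together with \eqref{eq:upper4}, this proves \eqref{eq:goal4} and hence the first assertion of Theorem~\ref{thm:sos}. \qed

\section{Arbitrary degree}

Now let $q\ge2$ be arbitrary and take $k=\lceil m^{3/4}\rceil$, so that $\e\asymp m^{-\frac38+3\delta}$. The function $\psi$ is defined as before.

\subsection{Cuts that hide their normal}
Let $\nu=\lceil30/\delta\rceil$ and $J=2q\nu$. Fix a smooth function $\beta_0:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $a\in\R$ put
$$
\alpha(a)=\beta_0\big(m^\delta\operatorname{dist}(a,\Z)\big),\qquad \beta(a)=\beta_0\big(2m^\delta\operatorname{dist}(a,\Z)\big).
$$
Take independent standard Gaussian vectors $\Gamma_1,\dots,\Gamma_J\in\R^m$ and independent uniform $\theta_1,\dots,\theta_J\in[0,1]$. With $\{\cdot\}$ denoting the fractional part, define for each grid point $y$
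\begin{gather*}
\omega_l(y)=\langle\Gamma_l,y\rangle+\theta_l,\qquad \widetilde G(y)=\langle v,y\rangle+\e\sum_{l=1}^J\{\omega_l(y)\},\\
\chi(y)=\prod_{\substack{I\subseteq\{1,\dots,J\}\\|I|=\nu}}\Big(1-\prod_{l\in I}\alpha(\omega_l(y))\Big),\\
f(y)=\chi(y)\sgn(\widetilde G(y)-t)+(1-\chi(y))\,\psi(\langle v,y\rangle-t).
\end{gather*}
A \emph{rough cut} of $V_s$ with threshold $t$ is obtained by rounding $f$ to $\pm1$ independently at each grid point. It agrees with $\sgn(G-t)$ wherever $|G-t|>J\e$.

\begin{lem}\label{lem:rough}
A rough cut $X$ of $V_s$ with threshold $t+O(1)$ satisfies $\I_{s'}\cp_s(X)\lesssim m\e$ for $s'\in\{1,2\}$. Moreover, consider at most four rough cuts that are independent given $v$, with thresholds that differ from $t$ by constants. If a polynomial of degree at most $2q$ in their values at grid points is $O(m^{22})$ on the discrete cube, then its conditional expectation given $v$ is neutral.
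\end{lem}

\begin{proof}
Let $y,y'$ be adjacent grid points that differ in the $j$th basis direction, and let $v_j$ be the corresponding coordinate of $v$. Since $\theta_l$ is uniform,
$$
\E|\{\omega_l(y)\}-\{\omega_l(y')\}|\le2\E|\omega_l(y)-\omega_l(y')|\le2\Delta .
$$
So, given $v$, we have $\E|\widetilde G(y)-\widetilde G(y')|\le\Delta(|v_j|+2J\e)$. It follows that the cut $\sgn(\widetilde G-t)$ has integrated cost $O(\sqrt m+m\e)=O(m\e)$. The rough cut differs from it at a given point with probability at most $\Pr[\chi<1]\lesssim m^{-\delta\nu}\le m^{-30}$, which is negligible. This proves the first assertion.

For the second assertion, let $P$ be the multilinear form of the polynomial. Its conditional expectation is the expectation of $P$ evaluated on the functions $f$. For nonempty $I\subseteq\{1,\dots,J\}$ define
$$
f^I=\chi\prod_{l\in I}(1-\beta(\omega_l))\cdot\sgn(\widetilde G-t)+(1-\chi)\,\psi(\langle v,\cdot\rangle-t).
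$$
We claim that every set $S$ of at most $2q$ grid points satisfies
\begin{equation}\label{eq:ie}
\prod_{y\in S}f(y)=\sum_{I\ne\emptyset}(-1)^{|I|+1}\prod_{y\in S}f^I(y).
\end{equation}
Expand both sides according to the set $S'\subseteq S$ of points at which the first summand is chosen. We may assume that $\chi\neq0$ on $S'$. Then each $y\in S'$ has $\beta(\omega_l(y))\ne0$ for fewer than $\nu$ indices $l$. As $J=2q\nu$, one of the numbers $c_l=\prod_{y\in S'}(1-\beta(\omega_l(y)))$ equals $1$. Hence
$$
\sum_{I\ne\emptyset}(-1)^{|I|+1}\prod_{l\in I}c_l=1-\prod_l(1-c_l)=1,
$$
which proves \eqref{eq:ie}.

Apply \eqref{eq:ie} to each of the rough cuts. This leaves $O(1)$ terms, in each of which every $f$ is replaced by some $f^I$. Fix such a term, and replace $v$ by $v+g/\sqrt k$, where $g\in\pm\mathcal D_1\cup\pm\mathcal D_2$. For each rough cut choose one $l\in I$ and substitute $\Gamma_l-m^{-3\delta}g$ for $\Gamma_l$. This change of variables introduces the density $\exp(m^{-3\delta}\langle\Gamma_l,g\rangle-m^{-6\delta}|g|^2/2)$.

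The phase $\omega_l(y)$ decreases by $m^{-3\delta}\langle g,y\rangle$, which is at most $2m^{-2\delta}$ in absolute value by \eqref{eq:bounded}. If $1-\beta$ is nonzero at the new phase, then that phase is at distance more than $m^{-\delta}/2$ from $\Z$, so no integer has been crossed. Since $\e m^{-3\delta}=1/\sqrt k$, the two changes in $\widetilde G(y)$ then cancel exactly.

Thus the discontinuous factor $\sgn(\widetilde G-t)$ may be kept at its original value. All the other factors are smooth functions of $\langle g,y\rangle$ whose $i$th derivatives are $O(m^{-2\delta i})$. The term therefore has the form required in Lemma~\ref{lem:taylor}, with $Z$ equal to $m^{-3\delta}$ times the sum of the chosen vectors $\Gamma_l$. Now (N) applies.
\end{proof}

\subsection{Perturbations in disjoint slabs}
The next lemma allows us to estimate many local perturbations of a cut at once, although the cut being perturbed varies. Products of cuts are taken coordinatewise, and $[x]$ denotes the point mass at $x$.

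\begin{lem}\label{lem:pack}
Let $K\ge2$, and let $H_0,\dots,H_K$ and $Z_0,\dots,Z_{K-1}$ be cuts. Suppose that the sets $\{H_i\ne H_{i+1}\}$ are pairwise disjoint, and that so are the sets $\{Z_i\ne H_i\}$. Let $\mathcal G$ be a group of cuts that contains all of the $H_iH_{i+1}$ and $Z_iH_i$. If $|c_i|\le1$ for all $i$, then $\sum_ic_i([Z_i]-[H_i])$ agrees, on polynomials of degree at most $q$, with a signed measure on $H_0\mathcal G$ of total variation $O((\log K)^q)$.
\end{lem}

\begin{proof}
For a cut $x$ and a set $S$ with $|S|\le q$, put $\widehat x(S)=\prod_{u\in S}x_u$. For a function of $S$, let its norm be the least value of $\sum|b_x|$ over its representations as $\sum_{x\in\mathcal G}b_x\widehat x$ with complex coefficients. This norm is submultiplicative.

Suppose that $W_i\in\mathcal G$ have disjoint negative sets and that $b_i\in[0,1]$. Then $\prod_i(1+rb_i(\widehat W_i-1))$ has norm at most $1$ for $r\in[0,1]$. It has degree at most $q$ in $r$, since $S$ meets at most $q$ of the negative sets. By Lagrange interpolation, its linear coefficient has norm $O(1)$. Consequently,
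\begin{equation}\label{eq:linear}
\Big\|\sum_ib_i(\widehat W_i-1)\Big\|\lesssim1\qquad\text{for all complex $b_i$ with }|b_i|\le1 .
\end{equation}
The function $n_i=\frac12\sum_{j<i}(1-\widehat{H_jH_{j+1}})$ takes values in $\{0,\dots,q\}$, and $\widehat H_i=\widehat H_0(-1)^{n_i}$. On this range, $(-1)^{n_i}$ is a fixed polynomial of degree $q$ in $n_i$.

For $0\le i,j<K$ we have $\1_{\{j<i\}}=\int_0^1e^{2\pi\mathrm i(i-j)\theta}D(\theta)\,\mathrm d\theta$, where $D$ is a Dirichlet kernel with $\int|D|\lesssim\log K$. By \eqref{eq:linear}, it follows that $n_i=\int_0^1e^{2\pi\mathrm ii\theta}A_\theta\,\mathrm d\theta$, where $A_\theta$ does not depend on $i$ and $\int\|A_\theta\|\,\mathrm d\theta\lesssim\log K$. Another application of \eqref{eq:linear} shows that $\sum_ic_i(\widehat{Z_iH_i}-1)n_i^a$ has norm $O((\log K)^a)$ for each $a\le q$. Since
$$
\widehat Z_i-\widehat H_i=\widehat H_0\big(\widehat{Z_iH_i}-1\big)(-1)^{n_i},
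$$
the lemma follows by taking real parts.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:sos}}
Choose $K=2^R\asymp m^{1/4}$. Put $t_i=t+3J\e i$ and $\eta=3J\e K$, so that $\eta\asymp m^{-\frac18+3\delta}$. On $V_1$, let $H_i=\sgn(G-t_i)$, and let $X_0,\dots,X_{K-1}$ be rough cuts with thresholds $t_0,\dots,t_{K-1}$ that are independent given $v$. If $v$ has type $1$, let $H_i^*=\sgn(G^*-t_i)$. Define primed cuts of $V_2$ in the same way, independently given $v$, with stars referring to type $2$.

Let $i,i'$ be independent and uniform in $\{0,\dots,K-1\}$. Define $T$ by \eqref{eq:T} with $X=X_i$, $H^*=H_i^*$, $X'=X'_{i'}$ and $H'^*=H'^*_{i'}$. By \eqref{eq:split} and $p_0\ge0$,
$$
T\le\I_1p_1(H^*)+\I_2p_2(H'^*)+(\I_2-\I_1)p_1(X)+\I_1p_0(H^*,X')+\I_2p_0(X,H'^*).
$$
Lemma~\ref{lem:rough} shows that $p_1(X)$ is neutral. Thus (a), (b) and (c) give, for some $c\gtrsim1$,
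\begin{equation}\label{eq:upperq}
T\le O(\sqrt k+\sqrt m\,\eta)-c\lambda .
\end{equation}

For the lower bound, condition on $(v,t)$. Reveal the $R$ binary digits of $i$, starting from the most significant one, and then reveal the rough cuts of $V_1$. Let $\D_0$ be the expectation over all of this randomness, and let $\D_1,\dots,\D_{R+1}$ be the successive martingale differences. Define $\D'_{r'}$ in the same way for $V_2$. The operators $\D_r\D'_{r'}$ are mutually orthogonal projections whose sum is the identity. So $T$ is the sum of $(R+2)^2$ contributions. We apply Lemma~\ref{lem:three} to each of them, with
$$
\xi_s=\D_r\D'_{r'}F(X,X'),\qquad \xi_1^*=\D_r\D'_{r'}F(H^*,X'),\qquad \xi_2^*=\D_r\D'_{r'}F(X,H'^*).
$$

The number $a_s^2$ is an alternating sum of at most four squared norms of conditional expectations of $F(X,X')$. Each of these is an average of terms $\I_s\langle F(X,X'),F(\widetilde X,\widetilde X')\rangle$ with fixed threshold indices. Here $\widetilde X$ is either $X$ itself or an independent rough cut, and similarly for $\widetilde X'$. Hence $|a_1-a_2|\lesssim m^{-8}$ by Lemma~\ref{lem:rough}. We claim that
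\begin{equation}\label{eq:dbound}
d_1^2\lesssim2^{r-r'}(\log K)^{4q}\frac{m\e}K\qquad\text{and}\qquad d_2^2\lesssim2^{r'-r}(\log K)^{4q}\frac{m\e}K .
\end{equation}

By symmetry it suffices to treat $d_1$. Freeze $v$, $t$ and all the rough cuts. Let $\mathcal G$ be the group generated by the cuts $H_jH_{j+1}$, $X_jH_j$ and $H_j^*H_j$. Let $\mathcal G'$ be generated by the cuts $H'_jH'_{j+1}$ and $X'_jH'_j$. Both $X_j$ and $H_j^*$ agree with $H_j$ outside the slab $\{|G-t_j|\le J\e\}$, and these slabs are disjoint. So Lemma~\ref{lem:pack} applies with $Z_j=X_j$, with $Z_j=H_j^*$, and with $Z_j=H_{j+1}$. It applies to the primed cuts as well.

Let $\mathcal M$ be the maximum of $\cp(x,x')$ over $x\in H_0\mathcal G$ and $x'\in H_0'\mathcal G'$. A pair that is separated by a product of cuts is separated by one of the factors. Moreover, all the cuts in these cosets agree with $\sgn(G-t)$ where $|G-t|>\eta$. Therefore (a), (b) and Lemma~\ref{lem:rough} give
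$$
\I_1\mathcal M\lesssim K(m\e+\sqrt m+\sqrt k)+\sqrt m\,\eta\lesssim Km\e .
$$
Also, $\|F\|^2\le\mathcal M$ on $H_0\mathcal G\times H_0'\mathcal G'$ by \eqref{eq:certificate}.

Write $F(\varrho,\varrho')$ for the integral of $F$ against a product of signed measures. Partition $\{0,\dots,K-1\}$ into $2^{\min\{r,R\}}$ equal intervals $I$, and put
$$
\varrho_I=\frac1{|I|}\sum_{j\in I}\big([H_j^*]-[X_j]\big).
$$
Partition it also into $2^{\max\{r'-1,0\}}$ equal intervals $I'$, and define $\varrho'_{I'}$ as follows.
\begin{itemize}
\item If $r'=0$, it is the average of the measures $[X_j']$.
\item If $1\le r'\le R$, it is half the difference between the averages of $[X'_j]$ over the two halves of $I'$.
\item If $r'=R+1$, then $I'=\{j\}$, and it is $[X'_j]-[H'_j]$.
\end{itemize}
The projection $\D_r$ is dominated by the conditional expectation at step $r$, and $\D'_{R+1}$ annihilates anything that does not depend on the rough cuts of $V_2$. So Jensen's inequality gives
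$$
d_1^2\lesssim2^{-r-r'}\,\I_1\sum_{I,I'}\|F(\varrho_I,\varrho'_{I'})\|^2 .
$$
For $r'\ge1$, telescoping expresses $\varrho'_{I'}$ as a combination of the measures $[X'_j]-[H'_j]$ and $[H'_{j+1}]-[H'_j]$ with $j\in I'$, with coefficients in $[-1,1]$. For $r'=0$ it is a probability measure on $H_0'\mathcal G'$. Take independent uniform signs $\sigma_I,\sigma'_{I'}$, and apply Lemma~\ref{lem:pack} in each of the two groups of variables. This gives
$$
\sum_{I,I'}\|F(\varrho_I,\varrho'_{I'})\|^2=\E_{\sigma,\sigma'}\Big\|F\Big(\sum_I\sigma_I\varrho_I,\sum_{I'}\sigma'_{I'}\varrho'_{I'}\Big)\Big\|^2\lesssim\Big(\frac{2^r}K\Big)^2(\log K)^{4q}\mathcal M .
$$
The last three displayed estimates prove \eqref{eq:dbound}.

The factors $2^{\pm(r-r')}$ cancel in the product $d_1d_2$. Hence Lemma~\ref{lem:three} gives $T\ge-O((\log K)^{4q+2}m\e/K)$. Comparing this with \eqref{eq:upperq}, we obtain
$$
\lambda\lesssim\sqrt k+\sqrt m\,\eta+(\log m)^{4q+2}\frac{m\e}K\lesssim(\log m)^{4q+2}\,m^{\frac38+3\delta}.
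$$
This completes the proof of Theorem~\ref{thm:sos}, and hence of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}
\bibitem{ARV} S. Arora, S. Rao and U. Vazirani, \emph{Expander flows, geometric embeddings and graph partitioning}, J. ACM 56 (2009).
\bibitem{BBHKSZ} B. Barak, F. Brand\~ao, A. Harrow, J. Kelner, D. Steurer and Y. Zhou, \emph{Hypercontractivity, sum-of-squares proofs, and their applications}, STOC 2012.
\bibitem{CNR} A. Chang, A. Naor and K. Ren, \emph{Optimal rounding for Sparsest Cut}, STOC 2025.
\bibitem{DKSV} N. Devanur, S. Khot, R. Saket and N. Vishnoi, \emph{Integrality gaps for sparsest cut and minimum linear arrangement problems}, STOC 2006.
\bibitem{GSZ} V. Guruswami, A. K. Sinop and Y. Zhou, \emph{Constant factor Lasserre integrality gaps for graph partitioning problems}, SIAM J. Optim. 24 (2014).
\bibitem{KM} D. Kane and R. Meka, \emph{A PRG for Lipschitz functions of polynomials with applications to sparsest cut}, STOC 2013.
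\bibitem{Kas} B. S. Kashin, \emph{Diameters of some finite-dimensional sets and classes of smooth functions}, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).
\bibitem{KS} S. Khot and R. Saket, \emph{SDP integrality gaps with local $\ell_1$-embeddability}, FOCS 2009.
\bibitem{KV} S. Khot and N. Vishnoi, \emph{The unique games conjecture, integrality gap for cut problems and embeddability of negative-type metrics into $\ell_1$}, J. ACM 62 (2015).
\bibitem{KP} S. Kwapie\'n and A. Pe\l czy\'nski, \emph{The main triangle projection in matrix spaces and its applications}, Studia Math. 34 (1970).
\bibitem{Las} J. B. Lasserre, \emph{Global optimization with polynomials and the problem of moments}, SIAM J. Optim. 11 (2001).
\bibitem{NY} A. Naor and R. Young, \emph{The integrality gap of the Goemans--Linial SDP relaxation for Sparsest Cut is at least a constant multiple of $\sqrt{\log n}$}, STOC 2017.
\bibitem{OZ} R. O'Donnell and Y. Zhou, \emph{Approximability and proof complexity}, SODA 2013.
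\bibitem{OAIhard} OpenAI, \emph{Constant-factor hardness of uniform sparsest cut}, preprint, September 2026, github.com/openai/math.
\bibitem{OAI} OpenAI, \emph{Near-square-root logarithmic integrality gaps for uniform sparsest cut}, preprint, September 2026, github.com/openai/math.
\bibitem{Par} P. Parrilo, \emph{Structured semidefinite programs and semialgebraic geometry methods in robustness and optimization}, Ph.D. thesis, Caltech, 2000.
\bibitem{Pis81} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, \'Ecole Polytechnique.
\bibitem{Pis86} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{RS} P. Raghavendra and D. Steurer, \emph{Integrality gaps for strong SDP relaxations of Unique Games}, FOCS 2009.
\end{thebibliography}

\end{document}
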